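\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\sL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}

\title{The boundary exponent of strongly connected\\ percolation on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let the edges of the half-plane square lattice be oriented uniformly at random.
We prove that the strongly connected cluster of a boundary vertex reaches
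distance $n$ with probability $n^{-5/8+o(1)}$. The exponent is the same along the
whole critical line of the isotropic resistor--diode model, except at the
undirected endpoint. The proof places these models and the divide-and-colour model
in one family of explorations, whose members differ at large scales only by a
drift.
\end{abstract}

\section{Introduction and results}

\subsection{Overview}

Percolation with one-way edges was studied in the early 1980s under the name of
the resistor--diode model \cite{DBP,Redner}. When no direction is preferred, the
set of vertices that can be reached from the origin has the law of an ordinary
percolation cluster \cite{McD}. So has the set from which the origin can be
reached. Their intersection, the \emph{strongly connected cluster}, depends on the
joint law of the two sets, about which this observation says nothing.

De Noronha et al.\ \cite{dN} found by simulation that critical strongly connected
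clusters have exponents of their own. Wang and Li \cite{WL}, and Newman,
Grassberger and Ziff \cite{NGZ}, have added further numerical evidence, and it is
conjectured that a wide range of isotropic directed models form one new
universality class. This raises two problems: to calculate the exponents, and to
prove that they do not depend on the model. We solve both for the boundary one-arm
exponent of the critical resistor--diode models on $\ZZ^2$. Its value is $5/8$. We
know of no published derivation or prediction of this number. Exponents in the
bulk are not treated here.

We grow the cluster by adding one directed cycle at a time. Each attempt to find a
cycle is a depth-first search, as in Tarjan's algorithm \cite{Tarjan}, and it
traces a percolation interface. The same three moves, taken with other
probabilities, grow a red component of the divide-and-colour model, in which
percolation clusters are coloured red with probability $r$. We show that the
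probabilities of the moves affect large scales only through one number, a drift.
The resistor--diode models all have the drift that corresponds formally to $r=-1$.
The boundary exponent of divide and colour is known for $0<r<1$. It solves an
analytic equation that is affine in the drift, and this equation may be continued
to $r=-1$. The main difficulty is to show that microscopic searches contribute
nothing but drift. It is met by an inequality that uses only planarity and
duality (Lemma \ref{lem:mart}).

Two substantial results are used without proof. One is the conformal invariance
of bond percolation on $\ZZ^2$, proved in the recent preprint \cite{OAI}; it is
the analogue of Smirnov's theorem \cite{Smirnov}. The other is the calculation of
divide-and-colour exponents by K\"ohler-Schindler and Lehmkuehler \cite{KSL},
which builds on work of Miller, Sheffield and Werner \cite{MSW}.

Some of our ideas have precedents. For uniform orientations, the value $r=-1$ is
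suggested by the convolution formula for the Tutte polynomial \cite{ELV,KRS},
although we make no use of that formula. Explorations driven by compensated jumps
and a drift are familiar from $\mathrm{CLE}_4$ \cite{WW}. The use of a martingale
observable over steps of small conformal size comes from \cite{LSW}.

The models and the main theorem occupy the rest of this section. The exploration
is introduced in Section \ref{sec:expl}, and the theorem is proved in Section
\ref{sec:proof}, subject to two lemmas whose proofs are in Section \ref{sec:rest}.

\subsection{Notation}

Each edge of $\ZZ^2$ carries two opposite \emph{arcs}. Let $\beta\in[0,\frac12]$.
Under $\PP_\beta$ the edges are independent. An edge has both arcs open with
probability $\beta$, neither arc open with probability $\beta$, and otherwise one
uniformly chosen arc open. This is the critical line of the isotropic
resistor--diode model. It contains the uniform orientation ($\beta=0$), the model
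with independent arcs ($\beta=\frac14$), and undirected percolation
($\beta=\frac12$). We write $X\to Y$ if a directed path of open arcs leads from
the set $X$ to the set $Y$.

By \emph{percolation} we mean bond percolation with parameter $\frac12$. Its law
is $\PP$ and its connections are written $\lra$; see \cite{Grimmett} for duality
and the Russo--Seymour--Welsh (RSW) estimates. In any subgraph,
\begin{equation}\label{eq:mcd}
\PP_\beta(X\to Y)=\PP(X\lra Y).
\end{equation}
Indeed, one may explore outwards from $X$, asking of each edge only whether its
outward arc is open. The same argument in the dual lattice shows that an annulus
is as likely to contain a clockwise directed circuit under $\PP_\beta$ as it is to
contain an open circuit under $\PP$.

Let $\Lambda_n=[-n,n]\times[0,n]$, and let $\partial\Lambda_n$ be the union of its
left, top and right sides. The letters $c,C$ denote positive constants whose
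values may change.

\subsection{Main result}

We work in the half-plane $\ZZ\times\{0,1,2,\dots\}$. Let
$S_0=\{x:0\to x\text{ and }x\to0\}$, and let $\rad(S_0)$ be the greatest distance
from $0$ to a vertex of $S_0$.

\begin{thm}\label{thm:main}
For every $\beta\in[0,\frac12)$,
\[
\PP_\beta\bigl(\rad(S_0)\ge n\bigr)=n^{-5/8+o(1)},\qquad n\to\infty.
\]
The same holds for
$\PP_\beta(0\to\partial\Lambda_n\text{ and }\partial\Lambda_n\to0)$.
\end{thm}

By \eqref{eq:mcd}, each of the two arms has exponent $\frac13$ on its own. The
joint exponent would be $\frac23$ if they were independent. It is $\frac13$ at
$\beta=\frac12$, so any positive density of one-way edges changes it.

\subsection{Divide and colour}

Let $r\in(0,1)$. Colour each percolation cluster of the half-plane red with
probability $r$ and blue otherwise, independently \cite{Hagg}. A \emph{red path}
is a lattice path with red vertices; its edges need not be open. Let $p_r(m,n)$ be
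the probability that a red path joins $\partial\Lambda_m$ to $\partial\Lambda_n$.
Set
\begin{equation}\label{eq:alpha}
\alpha(r)=\frac38\Bigl(\frac23-\theta\Bigr)\Bigl(\frac43-\theta\Bigr),
\qquad \theta=\frac2\pi\arctan\frac{\sqrt3\,r}{2-r}.
\end{equation}

\begin{thm}[{\cite[Theorem 1.2]{KSL}}]\label{thm:ksl}
For $r\in(0,1)$ and $1\le m\le n$, we have $p_r(m,n)=(m/n)^{\alpha(r)+o(1)}$ as
$n/m\to\infty$.
\end{thm}

This is the one-arm case of the cited theorem with cluster weight $q=1$. Its
hypothesis is that percolation loops converge to $\mathrm{CLE}_6$. That is
supplied by \cite{OAI}; see \cite{CN} for the passage from interfaces to the loops
in a domain. The function $\alpha$ is real-analytic on a neighbourhood of $[-1,1)$,
maps $[-1,1)$ into $(0,1)$, and satisfies $\alpha(-1)=\frac58$.

\section{The exploration}\label{sec:expl}

\subsection{The basic moves}

A \emph{Dobrushin domain} is a bounded simply connected domain $D\subset\RR^2$
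whose boundary, read anticlockwise, consists of four parts: a primal path (the
\emph{wired arc}), a segment from a vertex to the centre of an adjacent face (the
\emph{tip}), a dual path (the \emph{free arc}), and a second such segment (the
\emph{far end}). The boundary may touch itself. The graph of $D$ consists of the
edges with midpoints in $D$, the vertices of the wired arc being identified to a
single vertex $A$.

Let $e=Av$ be the first edge met on turning into $D$ about the primal end of the
tip. If $e$ or its dual $e^*$ already lies in the boundary, we slide the tip past
it. There are three moves.
\begin{itemize}
\item[$(+)$] Add $e$ to the wired arc.
\item[$(-)$] Delete $e$, that is, add $e^*$ to the free arc.
\item[$(0)$] Delete $e$ and make an \emph{excursion}. Let $J=\{v\}$, and let
$\Gamma$ consist of the end of $e^*$ that is not on the tip. Follow the percolation
interface that starts between them, with $J$ on its right and $\Gamma$ on its
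left. Each new edge met is incident to $J$ and borders $\Gamma$, and it is declared
open or closed by a fair coin. An open edge is added to $J$, and the dual of a
closed edge is added to $\Gamma$.
\end{itemize}
During an excursion the unexplored region has four boundary arcs, in the order
$A$, $\Gamma$, $J$, free arc. The excursion is \emph{attached} when $J$ meets $A$;
then $e$ and the exposed side of $J$ become part of the wired arc. It is
\emph{lost} when $\Gamma$ meets the free arc other than through $e^*$; then the
exposed side of $\Gamma$ becomes part of the free arc. Either may happen at once.
After each move we keep the Dobrushin domain adjacent to the far end, and discard
the rest.

The \emph{exploration} with weights $(p_+,p_-,p_0)$, where $p_0>0$, chooses
successive moves independently with these probabilities. Its \emph{bias} is
\begin{equation}\label{eq:bias}
b=\frac{p_+-p_--p_0}{2p_0}.
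\end{equation}

\subsection{Exploring the two models}

Let $I$ be a set of vertices adjacent to the free arc. For the resistor--diode
model, let $f(D)$ be the probability that $A\to I$ and $I\to A$ in the graph of
$D$. For divide and colour, let $f(D)$ be the probability that a red path joins
$A$ to $I$, the cluster of $A$ being red. We use the following weights.
\begin{equation}\label{eq:weights}
\begin{array}{lll}
\text{Resistor--diode, }\beta<\frac12: & (\beta,\ \beta,\ 1-2\beta), & b=-\frac12.\\[3pt]
\text{Divide and colour:} & (\frac{1+r}2,\ 0,\ \frac{1-r}2), & b=b(r):=\frac r{1-r}.
\end{array}
\end{equation}
Thus the bias does not depend on $\beta$, and it equals $b(-1)$.

\begin{prop}\label{prop:couple}
Each model may be coupled with its exploration so that the following holds after
every move, up to and including the first that reaches or discards a vertex of
$I$. If no vertex of $I$ has been reached or discarded, the conditional probability
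of the event defining $f$ is $f(D')$, where $D'$ is the current domain. If all of
$I$ has been cut off from $A$ by the free arc, it is $0$.
\end{prop}

\begin{proof}
Consider first $\PP_\beta$, and examine $e$. If both arcs are open we make the move
$(+)$, and if neither is open we make the move $(-)$. Suppose that only the arc
from $A$ to $v$ is open. We make an excursion, calling an edge open when its arc
out of the current vertex of $J$ is open. These are fair independent coins.

The exposed side of $J$ is always a directed path from $v$ to the current vertex.
Indeed, it changes only by gaining an open arc at its end, or by being cut back to
an earlier vertex. If the excursion is attached, this path and $e$ form a directed
cycle through $A$, and the cycle may be identified with $A$. All other examined
edges lie in the region that it cuts off. That region meets the rest of the graph
only in $A$, and is irrelevant.

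If the excursion is lost, a dual path separates a set $U\supseteq J$ from $A$.
Every edge crossed by this path has an endpoint in $J$, and its arc out of $U$ is
closed. No directed path leaves $U$. Hence the event fails if $I\subseteq U$, and
$U$ may be deleted if $I\cap U=\varnothing$. If only the arc from $v$ to $A$ is
open, we argue in the same way with all arcs reversed.

Now consider divide and colour. If $e$ is open, we make the move $(+)$. If $e$ is
closed, toss in advance the coin that will colour the cluster of $v$ should that
cluster not contain $A$. If the coin is red, the cluster of $v$ is red and adjacent
to $A$ whatever the other edges are, and we again make the move $(+)$. Otherwise,
with total probability $(1-r)/2$, we make an excursion. If it is attached, the
exposed side of $J$ belongs to the cluster of $A$, and the region behind it is
irrelevant. If it is lost, then $J$ is blue, so no red path enters $U$.
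\end{proof}

\subsection{Crossing probabilities along the exploration}

We now let time advance by one edge at each step, so that a stopping time may fall
within an excursion. Let $T$ be a segment of the free arc, and identify the
vertices adjacent to it to a single vertex, also called $T$. For percolation on
the unexamined edges, with $A$ and $J$ each wired, put
\[
M=\PP(A\lra T),\qquad K=\PP(J\lra T,\ J\nlra A)=\PP(A\cup J\lra T)-M.
\]
Between excursions we set $K=0$.

\begin{lemma}\label{lem:mart}
Let $\sigma$ be a stopping time by which no part of $T$ has been reached or
discarded. Then:
\begin{itemize}
\item[\rm(a)] $\EE[M_\sigma-bK_\sigma]=M_0$;
\item[\rm(b)] $\EE|M_\sigma-M_0|\le C(\EE K_\sigma)^{1/2}$, where $C$ depends only
on $p_0$.
\end{itemize}
\end{lemma}

Part (a) will determine the drift. Part (b) says that the exploration cannot make
macroscopic progress without macroscopic excursions. The proof is in Section
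\ref{sec:mart}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Excursions of $\mathrm{SLE}_6$}

We view a Dobrushin domain through a conformal map $\phi:\HH\to D$ that sends
$(-\infty,0)$ to the wired arc and $(0,\infty)$ to the free arc. The
\emph{resolution} of $\phi$ is $\dist(\phi(i),\partial D)$. For facts about
conformal maps and SLE we refer to \cite{Lawler}.

Given $L\le W\le R$, a \emph{stopped} $\mathrm{SLE}_6$ is a chordal
$\mathrm{SLE}_6$ from $W$, run until the time $\tau$ at which it first hits
$\RR\setminus(L,R)$. If $W\in\{L,R\}$ then $\tau=0$. We use conformal invariance in
the following form.

\begin{thm}\label{thm:sle}
As the resolution tends to infinity, the following hold uniformly over lattice
domains and marked boundary points.
\begin{itemize}
\item[\rm(a)] The probability of an open crossing between two boundary arcs, with
endpoints separated in conformal coordinates, is given by Cardy's formula up to
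$o(1)$.
\item[\rm(b)] The interface started from $\phi(W)$ and stopped on hitting
$\phi(\RR\setminus(L,R))$, pulled back to $\HH$, is close in law to stopped
$\mathrm{SLE}_6$, jointly with its driving function.
\end{itemize}
\end{thm}

For Jordan domains this is the case $q=1$ of \cite{OAI}. The passage to arbitrary
domains is a standard consequence of RSW. One takes a subsequence converging in the
Carath\'eodory sense and compares with an inner Jordan domain, using the continuity
of crossing probabilities \cite{SS} and the conformal form of the annulus bounds
\cite{KS}. This gives (a), and (b) follows from (a) and the tightness theorem of
\cite{KS}. See also \cite{BCL}.

For a stopped curve $\gamma$, let $g$ be its Loewner map at time $\tau$, with
$g(z)=z+O(1/z)$. Let $L_t,W_t,R_t$ be the images of the marked points at time $t$.
Define
\[
\rho=R_\tau-L_\tau,\qquad
\xi=\begin{cases}R_\tau&\text{if $\gamma$ lands on the left,}\\
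L_\tau&\text{if $\gamma$ lands on the right,}\end{cases}\qquad
\Delta=\bigl((W-L)(R-W)(R-L)\bigr)^{1/3}.
\]
The size $\rho$ is comparable to the diameter of $\gamma\cup[L,R]$, and $\xi$ is
the position of the new tip. Let $d=\dist(1,\gamma)$.

\begin{lemma}\label{lem:nu}
We have $\PP(\rho>s)\le C\Delta/s$ for $s\ge2(R-L)$. There is a measure $\nu$ on
curves started at $0$ such that, for every $s>0$, the measure
$\Delta^{-1}\PP(\gamma\in\cdot\,,\rho>s)$ converges weakly to
$\nu(\,\cdot\,,\rho>s)$ as $L,R\to0$, uniformly in $W\in(L,R)$. The measure $\nu$
is invariant under reflection in the imaginary axis, and
\begin{equation}\label{eq:tails}
\nu(\rho>s)=c_0/s,\qquad \nu(d<\eta)\le C\eta\quad(0<\eta\le\tfrac12).
\end{equation}
\end{lemma}

\begin{proof}
In the time scale $t'=\log(R_t-L_t)$, the ratio $x=(W_t-L_t)/(R_t-L_t)$ is a
diffusion with generator $\frac32x(1-x)\partial_x^2+(1-2x)\partial_x$, killed at
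$0$ and $1$. The function $e(x)=(x(1-x))^{1/3}$ is an eigenfunction with eigenvalue
$-1$. The Doob transform by $e$ is the Jacobi diffusion with drift $2(1-2x)$, whose
stationary density is $c_0e$. By its expansion in Jacobi polynomials, its
transition density divided by $c_0e$ tends to $1$ uniformly. Since
$(R-L)e(x)=\Delta$, it follows that
\[
\PP\bigl(\rho>s,\ x\in dx'\text{ when }R_t-L_t=s\bigr)=(c_0+o(1))\,\frac\Delta s\,dx'
\]
as $s/(R-L)\to\infty$, uniformly in $W$, with an upper bound of the same form when
$s\ge2(R-L)$. Apply this at a size $s'\ll s$. The curve drawn before that time has
diameter $O(s')$, and the later curve is an $\mathrm{SLE}_6$ from a configuration
of asymptotically uniform shape. This gives the convergence and the first part of
\eqref{eq:tails}. Reflection invariance is inherited from $\mathrm{SLE}_6$.

For the last bound, stop when $R_t-L_t$ equals a small constant. By locality, the
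rest of the curve is a stopped $\mathrm{SLE}_6$ aimed at $1$. Send this target to
$\infty$ by a M\"obius map. The event $d<\eta$ then requires size at least
$c/\eta$, and the first assertion applies.
\end{proof}

Put $Y=g'(1)/(g(1)-\xi)$ if $\gamma$ lands to the left of $1$, and $Y=0$ otherwise.
By Koebe's theorem $Y\le4/d$, and $Y=1+\xi+O(\rho^2)$ for small $\rho$. By
reflection, $\xi$ has integral zero over $\{s<\rho\le s'\}$. Hence
\begin{equation}\label{eq:Psi}
\Psi(h)=\lim_{s\downarrow0}\int_{\rho>s}(Y^h-1)\,d\nu
\end{equation}
exists for $0<h<1$. It is convex, and it is real-analytic because the same bounds
hold for complex $h$ with real part in $(0,1)$. Moreover $\Psi(0+)=-\nu(Y=0)<0$.

\subsection{Proof of Theorem \ref{thm:main}}

We deduce Theorem \ref{thm:main} from the next result, which treats all the models
of \eqref{eq:weights} together. Call a Dobrushin domain \emph{$(n,\eta)$-regular}
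if it contains the upper half-disc of radius $n$ about $(0,-\frac12)$, the diameter
of this half-disc lies on the free arc, and the wired arc has harmonic measure at
least $\eta$ from $(0,n/2)$.

\begin{thm}\label{thm:general}
There are absolute constants $\mu_0,\mu_1$ with the following property. Take any
model of \eqref{eq:weights}, with bias $b$. Let $0<h<1$, and put
\[
\Psi_b(h)=\Psi(h)+(\mu_0+\mu_1b)h.
\]
\begin{itemize}
\item[\rm(a)] Suppose $\Psi_b(h)<0$. Let $D$ be $\Lambda_{km}$, wired on
$\partial\Lambda_{km}$, and let $I=[-2m,2m]\times\{0\}$. Then
$\limsup_{m\to\infty}f(D)\le Ck^{-h}$ for all $k\ge4$.
\item[\rm(b)] Suppose $\Psi_b(h)>0$. Let $I=\{0\}$ and $\eta>0$. Then
$f(D)\ge cn^{-h}$ for all large $n$ and all $(n,\eta)$-regular $D$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first locate the zero of $\Psi_{b(r)}$ for $r\in(0,1)$. A \emph{crosscut} of a
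half-annulus is a path in it that joins its two bottom sides. The colouring is
positively associated \cite{KW}. By RSW we may therefore add a red crosscut of
$\Lambda_{2m}\setminus\Lambda_m$ to a red arm at constant cost, and so
$p_r(m,km)\le Cf(D)$ for the domain in (a). By Theorem \ref{thm:ksl}, if
$\Psi_{b(r)}(h)<0$ then $\alpha(r)\ge h$.

With probability at least $c$, the half-annulus $\Lambda_{2n}\setminus\Lambda_n$
has an open crosscut and the outermost one is red. The region inside it is
unexamined and $(n,\eta)$-regular for an absolute $\eta$. By (b), if
$\Psi_{b(r)}(h)>0$ then $p_r(1,n)\ge cn^{-h}$, and so $\alpha(r)\le h$. By
continuity in $h$,
\[
\Psi(\alpha(r))+\Bigl(\mu_0+\mu_1\frac r{1-r}\Bigr)\alpha(r)=0,\qquad 0<r<1.
\]
The left side is real-analytic on a neighbourhood of $[-1,1)$, so it vanishes at
$r=-1$. That is, $\Psi_{-1/2}(\frac58)=0$. Since $\Psi_{-1/2}$ is convex and is
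negative at $0+$, it is negative on $(0,\frac58)$ and positive on $(\frac58,1)$.

We turn to $\PP_\beta$. Let $\pi(m,n)$ be the probability that
$\Lambda_n\setminus\Lambda_m$ is crossed both outwards and inwards. By
\eqref{eq:mcd} and RSW, with probability at least $c$ there is a crosscut of
$\Lambda_{2m}\setminus\Lambda_m$ directed from left to right. Condition on the
innermost one. The edges outside it are unexamined, so with probability at least
$\pi(m,km)$ there are directed paths from it to $\partial\Lambda_{km}$ and back.
Both ends of the crosscut lie in $I$. Hence $f(D)\ge c\,\pi(m,km)$ in (a), and
\[
\limsup_{m\to\infty}\pi(m,km)\le Ck^{-h},\qquad h<\tfrac58.
\]
Disjoint half-annuli are independent. Taking $k$ large, we obtain
$\pi(1,n)\le n^{-5/8+o(1)}$, which gives both upper bounds.

For the lower bounds, consider the square annulus with centre $(0,10n)$ and radii
$n$ and $2n$. With probability at least $c$ it contains a clockwise directed
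circuit. Condition on the innermost one. Delete all edges outside $\Lambda_{20n}$,
and those crossed by a vertical dual path from the top of this box to the circuit.
The region outside the circuit is now an unexamined $(n,\eta)$-regular Dobrushin
domain, with $\eta$ absolute, whose wired arc is the circuit. If $0\to A$ and
$A\to0$, then $S_0$ contains the circuit. By (b), this has probability at least
$cn^{-h}$ for every $h\in(\frac58,1)$.
\end{proof}

It remains to prove Theorem \ref{thm:general}.

\subsection{One step of the exploration}

A \emph{step of size} $\eps$ is defined as follows. Run the exploration until the
first time $\sigma$ at which the examined edges leave
$\phi(\{|z|<\eps\})$. If an excursion is then in progress, complete it.

Let $g_\sigma$ map the pull-back of the unexplored region at time $\sigma$ onto
$\HH$, with $g_\sigma(z)=z+O(1/z)$. At high resolution a single edge has a small
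pull-back. Thus $g_\sigma(x)=x+O(\eps^2)$ and $g_\sigma'(x)=1+O(\eps^2)$ for $x$
bounded away from $0$. Let $[L,W]$ and $[W,R]$ be the images of the arcs $\Gamma$
and $J$. If no excursion is in progress, let $L=W=R$ be the image of the tip. These
points are $O(\eps)$. By Theorem \ref{thm:sle}, the image $\gamma$ of the rest of
the excursion may be replaced by a stopped $\mathrm{SLE}_6$, with an error that
vanishes as the resolution tends to infinity for fixed $\eps$. Put $a=\EE\Delta$.

\begin{lemma}\label{lem:rate}
There are $c,C$, depending only on the weights, such that $c\eps\le a\le C\eps$
whenever the resolution is large enough in terms of $\eps$.
\end{lemma}

The proof is in Section \ref{sec:rate}. Call a bounded random variable $X$,
determined by the step, \emph{admissible} if it has the following two properties.
\begin{itemize}
\item[(i)] There are constants $F_0,F_1$ such that
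$X=F_0+F_1\xi+O(\rho^2+\eps^2)$ when $\rho$ is small.
\item[(ii)] $X$ is a function of $\gamma$ and of finitely many quantities, known at
time $\sigma$, that tend uniformly to constants as $\eps\to0$. This function is
jointly continuous at those constants and $\nu$-almost every $\gamma$. We write
$F(\gamma)$ for its value there.
\end{itemize}

\begin{prop}\label{prop:step}
There are absolute constants $\mu_0,\mu_1$ such that every admissible $X$ satisfies
\begin{equation}\label{eq:gen}
\EE X=F_0+a\bigl(\sL F+o(1)\bigr),\qquad
\sL F:=\lim_{s\downarrow0}\int_{\rho>s}(F-F_0)\,d\nu+(\mu_0+\mu_1b)F_1.
\end{equation}
Here the resolution tends to infinity first, and then $\eps\to0$. The error is
uniform in the domain. It is also uniform in a parameter ranging over a compact
set, if {\rm(i)} is uniform and {\rm(ii)} holds jointly in that parameter.
\end{prop}

\begin{proof}
Fix a small $s$, and put $m_s=\EE[\xi;\rho\le s]$. By Lemma \ref{lem:nu},
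$\EE[\rho^2;\rho\le s]\le C\eps s$ for $\eps<s$. We apply (i) on $\{\rho\le s\}$,
and (ii) with Lemma \ref{lem:nu} on $\{\rho>s\}$, to obtain
\begin{equation}\label{eq:expand}
\EE X=F_0+F_1m_s+a\int_{\rho>s}(F-F_0)\,d\nu+O(\eps s)+o(\eps).
\end{equation}
The unknown $m_s$ is the same for all $X$, so it may be found from one example.

Take $T=\phi([1,2])$. Let $X^M$ and $X^K$ be the conditional probabilities, given
the completed step, of the events defining $M_\sigma$ and $K_\sigma$. By Theorem
\ref{thm:sle}(a) they are given in the limit by Cardy's formula in the regions cut
out by $\gamma$. They are continuous unless $\gamma$ touches an endpoint of $T$,
which is a $\nu$-null event. For small $\rho$ we have $X^K=0$, while $X^M$ is a
smooth function of $(g(1)-\xi)/(g(2)-\xi)$ with non-zero derivative, up to
$O(\eps^2)$. Both variables are therefore admissible, with $F_1^M\ne0$ and
$F_0^K=F_1^K=0$. The functions $F^M,F^K$ depend on neither the domain nor the
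weights.

By Lemma \ref{lem:mart}(a), $\EE[X^M-bX^K]=F_0^M$, up to an error that vanishes at
high resolution. Inserting this in \eqref{eq:expand}, we find that
$m_s=a(\mu_0+\mu_1b)+O(\eps s)+o(\eps)$, where
\[
\mu_0=-\frac1{F_1^M}\lim_{s\downarrow0}\int_{\rho>s}(F^M-F_0^M)\,d\nu,\qquad
\mu_1=\frac1{F_1^M}\int F^K\,d\nu.
\]
Substitute this value of $m_s$ in \eqref{eq:expand}, divide by $a\ge c\eps$, and
let $s\to0$.
\end{proof}

The operator $\sL$ is linear. It is also monotone among functions that agree for
small $\rho$. We use the same formula for unbounded $F$ when the integral
converges, so that $\sL(Y^h)=\Psi_b(h)$.

\subsection{Proof of Theorem \ref{thm:general}(a)}

Normalize $\phi$ so that the segment of the free arc beneath $I$ is
$\phi([1,1+\lambda])$. Initially $\lambda\le C/k$. After a step that leaves $I$
intact, $\lambda$ is replaced, up to $O(\eps^2)$ in the marked points, by
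\[
\lambda'=\frac{g(1+\lambda)-g(1)}{g(1)-\xi}.
\]
Let $V=\min(\lambda^h,1)$ while $I$ is intact, $V=0$ if all of $I$ has been cut off
from $A$, and $V=1$ otherwise. The value $V'$ after a step is admissible for
$0<\lambda<1$.

We claim that $\lambda^{-h}\sL V'\to\Psi_b(h)$ as $\lambda\to0$. For small $\rho$ we
have $\lambda'/\lambda=1+\xi+O(\rho^2)$, uniformly in $\lambda$. On
$\{d\ge2\lambda\}$, the distortion theorem gives $\lambda^{-h}V'\le Cd^{-h}$, and
$\lambda^{-h}V'\to Y^h$. The set $\{d<2\lambda\}$ contributes $O(\lambda^{1-h})$ by
\eqref{eq:tails}. The claim follows by dominated convergence. So there is
$\lambda_0\in(0,1)$ such that $\sL V'\le-c\lambda^h$ for $\lambda\le\lambda_0$.

Fix $\delta>0$. By Proposition \ref{prop:step} and Lemma \ref{lem:rate}, we may
choose $\eps,\zeta>0$ and a resolution threshold above which
\[
\EE V'\le V-\zeta,\qquad \delta\le\lambda\le\lambda_0.
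\]
Make steps of size $\eps$, renormalizing $\phi$ after each. Stop when $I$ is no
longer intact, when $\lambda$ leaves $[\delta,\lambda_0]$, when the resolution falls
below the threshold, or after $N$ steps. We bound the contribution of each
possibility to $f(D)$, using Proposition \ref{prop:couple}.

The probability of stopping with $V\ge\lambda_0^h$ is at most $Ck^{-h}$, since $V$
is a supermartingale. The probability of making $N$ steps is at most $1/(\zeta N)$.
If $I$ has been cut off, the contribution is zero.

After a step that leaves $I$ intact, the ratio of the new resolution to the old is
tight in $(0,\infty)$, by Theorem \ref{thm:sle}(b) and Koebe's theorem. For fixed
$k$ the initial resolution is of order $m$. Therefore the resolutions during the
first $N$ steps tend to infinity in probability as $m\to\infty$.

Finally, suppose that we stop with $\lambda<\delta$. There are of order
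$\log(1/\delta)$ disjoint half-annuli of fixed modulus about $1$ that separate $I$
from $A$. By Theorem \ref{thm:sle}(a), each has an open crosscut enclosed by a dual
crosscut with probability at least $c$, independently of the others. In the
resistor--diode model, \eqref{eq:mcd} now shows that $A\to I$ has probability at
most $C\delta^c$. In divide and colour, these open crosscuts belong to distinct
clusters, none containing $A$, and one blue crosscut blocks every red path. The
same bound follows.

Altogether $\limsup_mf(D)\le Ck^{-h}+1/(\zeta N)+C\delta^c$. Let $N\to\infty$ and
then $\delta\to0$. \qed

\subsection{Proof of Theorem \ref{thm:general}(b)}

Here we follow the exploration down to the scale of the lattice. We must therefore
keep the explored part of the free arc away from the target.

Normalize $\phi$ by $\phi(1)=(0,-\frac12)$, and let $\phi_0$ be its initial value.
By regularity and Koebe's theorem, $\phi_0$ extends by reflection to a disc of
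radius $c$ about $1$, and $|\phi_0'(1)|\asymp n$. At a later time write
$\phi=\phi_0\circ\psi$ and $Z=1/\psi'(1)$. Let $u\in[0,1)$ be least such that
$\psi$ maps $(u,\infty)$ into $\RR$. Initially $Z=1$ and $u=0$. In the limit of
small steps, $Z$ is multiplied by $Y$, and $u$ is replaced by
\[
u'=\frac{\max\{g(u),R_\tau\}-\xi}{g(1)-\xi},
\]
where $g(u)$ is read as $R_\tau$ if $u$ has been swallowed.

Suppose that $u\le1-\delta$. Then $\psi$ extends by reflection to the disc of
radius $\delta$ about $1$, where it omits $0$. Koebe's theorems give
$Z\ge\delta/4$. They also show, with constants depending on $\delta$ and $\eta$,
that
\begin{equation}\label{eq:res}
\begin{gathered}
\text{the resolution is of order $n/Z$, and the domain contains}\\
\text{a half-disc about $\phi(1)$ whose radius has the same order.}
\end{gathered}
\end{equation}

Let $w$ be a smooth positive function on $[0,1)$ that is constant on $[0,\frac14]$
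and equals $(1-u)^{-h}$ on $[\frac12,1)$. We claim that
\begin{equation}\label{eq:lyap}
\sL\bigl(Y^hw(u')\bigr)\le C,\qquad 0\le u<1.
\end{equation}
Put $t=1-u$. Koebe's theorem gives $Y/(1-u')\le4/\min(t,d)$. With
\eqref{eq:tails} and the smoothness of $w$, this proves \eqref{eq:lyap} for
$u\le\frac34$. Let $u>\frac34$. The event $u'<\frac12$ requires $\rho\ge c$, so it
contributes a bounded amount. On $\{d\ge2t,\ Y>0\}$,
\[
\frac Y{1-u'}=\frac{g'(1)}{g(1)-g(u)}
=\frac1t\Bigl(1+O\Bigl(\frac{t\min(\rho^2,1)}d\Bigr)\Bigr).
\]
In particular $F_1=0$. By \eqref{eq:tails}, this set contributes at most
$Ct^{1-h}\log(1/t)$, and the set $\{d<2t\}$ contributes at most $Ct^{1-h}$. The set
$\{Y=0\}$ contributes negatively. This proves \eqref{eq:lyap}.

Let $\chi(u)=\max\{1-\delta^hw(u),-1\}$, and consider
\[
F=Y^h\chi(u')\,1_{\{Y\le N\}},
\]
where $N>1$ is not an atom of $Y$ under $\nu$. The corresponding variable is
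admissible, uniformly for $u\in[0,1-\delta]$. For small $u$, property (i) holds
because $\chi$ is constant on $[0,\frac14]$. By \eqref{eq:lyap},
\[
\sL F\ge\Psi_b(h)-\int_{Y>N}Y^h\,d\nu-C\delta^h.
\]
Choose $N$ large and $\delta$ small, so that the right side is positive,
$\chi(0)\ge\frac12$, and $\chi>0$ precisely on $[0,1-\delta)$. Then choose $\eps$
as in Proposition \ref{prop:step}, and a large constant $\ell$.

Make steps of size $\eps$. Declare failure if the target is reached or discarded,
if $u\ge1-\delta$, or if one step multiplies $Z$ by more than $N$. Declare success
if $Z\ge n/\ell$ before failure. One of the two occurs, since each step examines an
edge. Let $V=Z^h\chi(u)$ before failure, and $V=0$ afterwards. By \eqref{eq:res},
the resolution is at least $c\ell$ before each step. So for large $\ell$,
Proposition \ref{prop:step} shows that $V$ is a submartingale. It starts at
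$\chi(0)\ge\frac12$ and never exceeds $(Nn/\ell)^h$. Hence success has probability
at least $cn^{-h}$.

By Proposition \ref{prop:couple}, it suffices to show that $f(D')\ge c(\ell)$ for a
successful domain $D'$. By \eqref{eq:res}, $D'$ contains a half-disc of radius of
order $\ell$ about the target. Start a Brownian motion at a uniform point of a
smaller disc, with radius of the same order, in the middle of this half-disc. With
probability at least $c$, independent of $\ell$, it leaves $D'$ through the wired
arc before travelling a distance $C\ell$. The dual edges crossed by such a
trajectory give a lattice path from the half-disc to $A$. The probability of
crossing any given dual edge on the way tends to $0$ as $\ell\to\infty$. So for
large $\ell$, no single edge separates $0$ from $A$ in the part of the graph within
distance $C\ell$ of $0$. By Menger's theorem, this part contains two edge-disjoint
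paths from $0$ to $A$. With probability at least $c(\ell)$, one is open outwards and
the other inwards. For divide and colour, we ask that one of them be open. \qed

\section{Remaining proofs}\label{sec:rest}

\subsection{Proof of Lemma \ref{lem:mart}}\label{sec:mart}

Within an excursion, $M$ and $K$ are martingales. When an excursion ends before
time $\sigma$, $K$ has become $0$, and passing to the new Dobrushin domain does not
change $M$. At the start of a move, let $k$ be the probability that $e$ is pivotal
for $A\lra T$. Equivalently, $k$ is the probability that $v\lra T$ and $v\nlra A$
without using $e$. The move $(+)$ raises $M$ by $k/2$. The other two moves lower it
by $k/2$, and the move $(0)$ also sets $K=k$. The expected changes of $M$ and $K$
are thus $(p_+-p_--p_0)k/2$ and $p_0k$. By \eqref{eq:bias} this proves (a). It also
gives
\begin{equation}\label{eq:sumk}
\EE K_\sigma=p_0\,\EE\sum k,
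\end{equation}
where the sum is over the moves begun by time $\sigma$.

We shall show that, for a single excursion started with $K=k$ and stopped at
$\sigma$ if necessary,
\begin{equation}\label{eq:qv}
\EE\sum_t(M_{t+1}-M_t)^2\le Ck.
\end{equation}
Given this, \eqref{eq:sumk} shows that the martingale part of $M_\sigma-M_0$ has
second moment at most $C\,\EE K_\sigma$, and that its compensator has absolute mean
at most $C\,\EE K_\sigma$. Part (b) follows.

During the excursion the graph is planar, with the vertices $A,J,T$ on its outer
boundary. Between them lie three outer dual vertices: $\Gamma$ between $A$ and $J$,
$\Phi_1$ between $J$ and $T$, and $\Phi_2$ between $T$ and $A$. Define
\begin{align*}
Q&=\PP(J\lra A),\\
M^-&=\PP(A\lra T\text{ without using }J),\\
M^+&=1-\PP(\Phi_1\text{ is dual-connected to }\Phi_2\text{ without using }\Gamma).
\end{align*}
Then $Q$ is a martingale and $M^-\le M\le M^+$. Since $J$ and $\Gamma$ grow, $M^-$
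is non-increasing and $M^+$ is non-decreasing. The next edge is incident to $J$ and
borders $\Gamma$, so it affects neither of the last two events. Therefore
$M_t^-\le M_{t+1}\le M_t^+$. We claim that
\begin{equation}\label{eq:env}
(1-Q)(M-M^-)\le K,\qquad Q(M^+-M)\le K.
\end{equation}

For the first inequality, reveal the cluster of $T$ in the graph with $J$ removed,
together with all edges incident to it. With probability at least $M-M^-$, this
cluster avoids $A$ and has an open edge to $J$. The remaining edges fail to join
$J$ to $A$ with conditional probability at least $1-Q$. In that case the event
defining $K$ occurs.

For the second, reveal likewise the dual cluster of $\Phi_2$ with $\Gamma$ removed.
With probability at least $M^+-M$, it avoids $\Phi_1$ and is joined to $\Gamma$. The
remaining dual edges fail to join $\Gamma$ to $\Phi_1$ with conditional probability
at least $Q$, because an open path from $J$ to $A$ excludes such a connection. In
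that case $\Gamma$ is joined to $\Phi_2$, so $J\nlra A$. Also $\Phi_1$ is joined to
neither, so $J\lra T$. This proves \eqref{eq:env}.

The two possible increments of $M$ are opposite. Hence
\begin{equation}\label{eq:incr}
|M_{t+1}-M_t|\le\min(M_t-M_t^-,\,M_t^+-M_t)\le2K_t.
\end{equation}
Divide the excursion into alternating \emph{upper} and \emph{lower periods},
beginning with an upper period if $Q\ge\frac12$. An upper period ends when
$Q<\frac13$, and a lower period ends when $Q>\frac23$. The last period ends when we
stop. By the monotonicity of $M^+$,
\[
\EE\bigl[(M_t^+-M_{t+1})^2\bigm|\mathcal F_t\bigr]
\ge(M_{t-1}^+-M_t)^2+\EE\bigl[(M_{t+1}-M_t)^2\bigm|\mathcal F_t\bigr].
\]
So if an upper period ends at time $\varsigma$, the expected sum of squared
increments over that period is at most $\EE(M^+_{\varsigma-1}-M_\varsigma)^2$. By
\eqref{eq:env} and \eqref{eq:incr}, this is at most $25\,\EE K_{\varsigma-1}^2$. The
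same holds for lower periods, using $M^-$.

It remains to sum $K^2_{\varsigma-1}$ over the periods. The martingale $K$ exceeds
$2^{-j-1}$ with probability at most $2^{j+1}k$. After it first does so, the expected
number of periods is bounded by an absolute constant, by the upcrossing inequality
for $Q$. The periods with $K_{\varsigma-1}\in(2^{-j-1},2^{-j}]$ therefore contribute
at most $C4^{-j}2^{j}k$. Summing over $j\ge0$ gives \eqref{eq:qv}. \qed

\subsection{Proof of Lemma \ref{lem:rate}}\label{sec:rate}

The upper bound holds because $\Delta\le R-L\le C\eps$. For the lower bound we may
rescale $\HH$ so that $\eps=1$. Suppose that $\EE\Delta\to0$ along a sequence of
domains whose resolution tends to infinity. All limits below are in probability.

Since $\Delta\to0$, the point $W$ is within $o(1)$ of one of $L$ and $R$. Let
$\xi_0$ be the other. The stopped $\mathrm{SLE}_6$ has diameter $o(1)$, and the new
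tip is $\xi_0+o(1)$. Take $T=\phi([x,y])$ with $5\le x<y$. By Theorem
\ref{thm:sle}, $K_\sigma\to0$ and
\[
M_0=\mathcal C(x/y)+o(1),\qquad
M_\sigma=\mathcal C\Bigl(\frac{g_\sigma(x)-\xi_0}{g_\sigma(y)-\xi_0}\Bigr)+o(1),
\]
where $\mathcal C$ is the strictly monotone function given by Cardy's formula. By
Lemma \ref{lem:mart}(b), $M_\sigma-M_0\to0$.

The maps $g_\sigma$ form a normal family on $\{|z|>2\}$, and $\xi_0$ is bounded. In
any subsequential limit in law, $g_\sigma(x)-\xi_0$ is proportional to $x$ on
$[5,\infty)$. The normalization at infinity then forces $g_\sigma(x)=x$ and
$\xi_0=0$. So $\xi_0\to0$, and the half-plane capacity of the explored set tends to
$0$. Its height therefore tends to $0$ as well.

The last edge examined is thus within $o(1)$ of $1$ or $-1$. It is accessible from
outside the unit disc, so $|W|\to1$. It follows that $R-L\ge1-o(1)$. Hence an
excursion is in progress, and the pull-back of $J$ or of $\Gamma$ has diameter at
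least $c$.

The coins tossed during excursions are fair and independent, and each edge is
examined at most once. They may therefore be completed to a percolation
configuration on $D$. With probability tending to $1$, this configuration has an
open or dual-open path whose pull-back has diameter at least $c$ and lies in
$[-2,2]\times[0,\eta]$, for any fixed $\eta>0$. Such a path crosses at least
$c/\eta$ consecutive squares of side $\eta$. By Theorem \ref{thm:sle}(a) and
independence, this has probability at most $C\eta^{-1}e^{-c/\eta}+o(1)$. For small
$\eta$ this is a contradiction. \qed

\end{document}
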